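\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bbS{\mathbb{S}}
\def\calS{\mathcal{S}}
\def\calD{\mathcal{D}}
\def\calX{\mathcal{X}}
\def\e{\varepsilon}
\def\hu{\hat{u}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Nonradial Ginzburg--Landau solutions]{Infinitely many nonradial entire solutions of $\Delta u+(1-|u|^2)u=0$\\ with prescribed degree in $\R^N$, $N\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\ge 4$ and every integer $d$ we construct infinitely many inequivalent solutions $u:\R^N\to\R^N$ of the Ginzburg--Landau system
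\[
\Delta u+(1-|u|^2)u=0
\]
that have degree $d$ at infinity and satisfy $|u(X)|=1+O(|X|^{-2})$.
The case $d=\pm1$ answers a symmetry question of Brezis in the negative in every dimension $N\ge 4$.
With this rate of convergence the answer is known to be affirmative for $N=2,3$.
The proof combines the oscillation around a singular solution of three variables with Borsuk's theorem.
\end{abstract}
\maketitle

\section{Introduction and Main results}

This paper deals with smooth solutions $u:\R^N\to\R^N$ of the Ginzburg--Landau system
\begin{equation}\label{GL}
\Delta u+(1-|u|^2)u=0\ \ \textrm{in}\ \ \R^N.
\end{equation}
If $|u(X)|\to1$ as $|X|\to\infty$, then $u/|u|$ has the same degree on all large spheres. We denote this degree by $\deg_\infty u$.
There is exactly one solution of the form
\[
U(X)=f(|X|)\frac{X}{|X|},\qquad f\ge0,\quad f(\infty)=1
\]
(see \cite{AF97} for $N\ge3$). It has degree one and satisfies
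\begin{equation}\label{rate}
|u(X)|=1+O(|X|^{-2})\ \ \textrm{as}\ \ |X|\to\infty.
\end{equation}
We call $u$ and $\tilde u$ equivalent if $\tilde u(X)=Au(BX+X_0)$ for some $A,B\in O(N)$ and $X_0\in\R^N$.
Brezis \cite{B99} asked whether a solution with $\deg_\infty u=\pm1$ and $|u|\to1$, possibly at a good rate, has to be equivalent to $U$.
Our main result says that this fails in every dimension $N\ge4$.

\begin{maintheorem}\label{A}
Let $N\ge4$. The system (\ref{GL}) has infinitely many pairwise inequivalent solutions that satisfy (\ref{rate}) and $\deg_\infty u=1$ and are not equivalent to $U$.
\end{maintheorem}

We tell the solutions apart by the growth of their energy. Let $S:=\bbS^{N-1}$ and
\[
e(u):=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2,\qquad
\Theta(u;P,r):=\frac{r^{2-N}}{|S|}\int_{B_r(P)}e(u).
\]
For a solution, $\Theta(u;P,r)$ is nondecreasing in $r$. Its limit $\Theta(u)$ as $r\to\infty$ does not depend on $P$, and equivalent solutions have the same limit.
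Hence Theorem~\ref{A} is a consequence of the case $d=1$ of the next theorem.

\begin{maintheorem}\label{B}
Let $N\ge4$, and let $d\neq0$ be an integer. There are solutions $u_1,u_2,\ldots$ of (\ref{GL}), each of which satisfies (\ref{rate}), $|\nabla u_j(X)|=O(|X|^{-1})$ and $\deg_\infty u_j=d$, such that
\[
\Theta(u_1)<\Theta(u_2)<\cdots\rightarrow|d|.
\]
\end{maintheorem}

The case of degree zero is treated in Section~4.

When $N=2$, Mironescu \cite{M96} proved that a solution of degree $\pm1$ with $\int(1-|u|^2)^2<\infty$ is equivalent to $U$.
When $N=3$, Millot and Pisante \cite{MP10} proved the same for solutions of degree $\pm1$ that satisfy (\ref{rate}).
With Theorem~\ref{A}, this decides the question under (\ref{rate}) in all dimensions: \emph{degree $\pm1$ forces radial symmetry if and only if $N\le3$.}
We do not settle the case $N=3$ when no rate of convergence is assumed.

For general $N\ge3$, Pisante \cite{P11} characterized $U$ by the conditions $|u|\to1$, $\deg_\infty u=\pm1$ and $\Theta(u)=\frac{N-1}{2(N-2)}$.
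By Theorem~\ref{B}, the last condition cannot be weakened to $\Theta(u)<1$ when $N\ge4$.
Farina \cite{F04} found a counterexample to the question of Brezis for $N=8$ and left the other dimensions as an open problem. Ge and Xie \cite{GX10} found one for $N=6$.
Both examples have the separated form $f(|X|)\Phi(X/|X|)$, where $\Phi$ is a harmonic polynomial self-map of the sphere that comes from an isoparametric function.
That approach needs a special algebraic map in the given dimension.
To the best of our knowledge, no counterexample was known for $N\neq6,8$.

We now describe the method. It starts from an idea that Miyamoto \cite{Mi15} used for $\Delta U+e^U=0$, following the work of Dancer, Guo and Wei \cite{DGW12} on the Lane--Emden equation.
There, the equation on the sphere has a singular solution that comes from a Euclidean space of lower dimension.
Near its singular set, and in a logarithmic variable, the equation tends to an autonomous one for which this solution is a spiral point.
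Infinitely many regular solutions are then found by counting half turns.

Our singular solution is a harmonic map $u_*:\R^N\to S$ that depends on three variables only and has $\Theta(u_*)=|d|$.
The limit equation (\ref{spiral}) has a spiral for every $N$.
We cannot count half turns, because the problem does not reduce to an ODE.
Instead, we use the oscillation to build a $k$-dimensional sphere of boundary data whose energy is strictly less than that of $u_*$.
Borsuk's theorem selects data for which the Dirichlet problem in a large ball has a solution that satisfies $k$ linear constraints.
Letting the radius tend to infinity, we obtain an entire solution.
The constraints push its density $\Theta$ up towards $|d|$, and the Pohozaev identity keeps it strictly below $|d|$.
This gap excludes singularities of the blow-down, and (\ref{rate}) follows.
The blow-down is a harmonic self-map of $S$. It is not prescribed in advance.

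Several ingredients come from the theory of harmonic maps.
Our symmetry class is a version of Smith's join \cite{Sm75}.
The spiral at the equator map was used by J\"ager and Kaul \cite{JK83}, and infinite families of harmonic maps between spheres were obtained by ODE methods in \cite{BC97,Si16}.
Corlette and Wald \cite{CW01} explained such families by a reflection symmetry and a singular map of infinite index. They also proved an ODE version of the energy inequality in Lemma~\ref{cone}.
The use of a stability inequality to obtain strong convergence goes back to \cite{HW99,LW06}; see also \cite{KS24}.

Section~2 collects standard tools and introduces the symmetry class and the map $u_*$.
Section~3 contains the proof of Theorem~\ref{B}.
In Section~4 the construction is adapted to degree zero.

\section{Preliminaries}

A solution $u\in C^2(\bar B_r(P))$ of the equation in (\ref{GL}) satisfies the Pohozaev identity
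\begin{equation}\label{poh}
(N-2)\int_{B_r}e(u)+\frac12\int_{B_r}(1-|u|^2)^2=r\int_{\partial B_r}\left(e(u)-|\partial_ru|^2\right).
\end{equation}
Equivalently,
\begin{equation}\label{mon}
|S|\frac{d}{dr}\Theta(u;P,r)=r^{2-N}\int_{\partial B_r}|\partial_ru|^2+\frac{r^{1-N}}{2}\int_{B_r}(1-|u|^2)^2 .
\end{equation}
The following estimate is well known \cite{Sc84,CS89}. We include its short proof.

\begin{proposition}\label{eps}
There is $\e_0=\e_0(N)>0$ such that if $u$ solves (\ref{GL}), $|u|\le1$ and $\Theta(u;P,r)\le\e_0$, then $e(u)(P)\le16r^{-2}$.
\end{proposition}

\begin{proof}
Let $e:=e(u)$ and $q:=1-|u|^2$. Differentiating the equation, we get $-\Delta e\le 2q|\nabla u|^2-q^2|u|^2$.
Where $|u|\ge1/2$, the right-hand side is at most $4|\nabla u|^4\le16e^2$. Elsewhere it is at most $4e$, and $e\ge9/64$. Thus $-\Delta e\le29e^2$.

Let $P_1$ maximize $(r/2-|X-P|)^2e(X)$ over $\bar B_{r/2}(P)$. Put $e_1:=e(P_1)$ and $2\sigma:=r/2-|P_1-P|$. We may assume that the maximum is positive. Then $e\le4e_1$ in $B_\sigma(P_1)$.
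If $\sigma^2e_1\ge1$, then the mean value inequality in the ball of radius $e_1^{-1/2}$ and (\ref{mon}) give
\[
1\le C\,\Theta(u;P_1,e_1^{-1/2})\le C\,\Theta(u;P_1,r/2)\le 2^{N-2}C\e_0 .
\]
This is false for small $\e_0$. Hence $(r/2)^2e(P)\le4\sigma^2e_1<4$.
\end{proof}

An $H^1_{\rm loc}$ map $h$ into $S$ is called weakly harmonic if $-\Delta h=|\nabla h|^2h$ in the sense of distributions.
We use three classical facts.

\begin{proposition}\label{facts}
{\rm (i)} {\rm (\cite{HKW77})} A weakly harmonic map with values in a compact subset of an open hemisphere is smooth.

{\rm (ii)} {\rm (Picone's inequality)} Let $\Omega$ be a domain in $\R^N$ or in $S$, and let $\lambda\in L^\infty(\Omega)$. Suppose that $\phi\in C^1(\Omega)$ is a positive weak solution of $-\Delta\phi=\lambda\phi$. Then
\[
\int_\Omega\left(|\nabla\eta|^2-\lambda\eta^2\right)\ge\int_\Omega\phi^2\left|\nabla\frac{\eta}{\phi}\right|^2\ \ \textrm{for}\ \ \eta\in H^1_0(\Omega).
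\]
In particular, the left-hand side is nonnegative, and it vanishes only if $\eta$ is a constant multiple of $\phi$.

{\rm (iii)} {\rm (Borsuk's theorem, \cite[\S8]{D85})} Let $\Omega$ be a bounded open symmetric neighborhood of $0$ in a Banach space, and let $K$ be an odd continuous compact map on $\bar\Omega$. If $I-K$ takes values in a proper closed subspace, then it has a zero on $\partial\Omega$.
\end{proposition}

In (ii) there is equality for $\eta\in C_c^\infty(\Omega)$, and the general case follows from Fatou's lemma.
In (iii), if there were no zero on $\partial\Omega$, then the Leray--Schauder degree would be odd and the image would contain a neighborhood of $0$.

Next we introduce the symmetry class. From now on $N\ge4$, $l:=N-3$, and $d\ge1$ is fixed. We write
\[
X=(x,y)\in\R^3\times\R^l,\quad x=(\rho e^{i\theta},x_3)\in\C\times\R,\quad u=(v,W)\in\R^3\times\R^l .
\]
The group $G:=O(2)\times O(1)\times O(l)$ acts on $X$ in the standard way. It acts on $u$ in the same way, except that the elements $z\mapsto e^{i\beta}z$ and $z\mapsto e^{i\beta}\bar z$ of $O(2)$ act as $z\mapsto e^{id\beta}z$ and $z\mapsto e^{id\beta}\bar z$.
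The equivariant maps are those of the form
\begin{equation}\label{ansatz}
v=(f_1e^{id\theta},\,f_2\sgn x_3),\qquad W=w\frac{y}{|y|},
\end{equation}
where $f_1$, $f_2$ and $w$ are real functions of $(\rho,|x_3|,|y|)$.
We call an equivariant $u$, or its part $v$, \emph{admissible} if $f_1\ge0$ and $f_2\ge0$.
A continuous equivariant $v$ vanishes on the \emph{axis} $\{x=0\}$.

By a \emph{chamber} we mean one of the following convex open subsets $D$ of $\R^N$, each equipped with a unit vector $n_D\in\C\times\R$:
\begin{align*}
D&=\{\rho>0,\ |\theta-\beta|<\tfrac{\pi}{2d}\}, & n_D&=(e^{id\beta},0)\qquad(\beta\in\R),\\
D&=\{\pm x_3>0\}, & n_D&=(0,\pm1).
\end{align*}
The chambers cover $\{x\neq0\}$.
If $v$ is equivariant, then $v_D:=v\cdot n_D$ is odd under the reflections in the walls of $D$, so it vanishes on $\partial D$. Admissibility means that $v_D\ge0$ in $D$ for every $D$.
For each Cartesian component $v^\alpha$, the space is tiled by finitely many chambers in which $v^\alpha=\pm v_D$.
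Thus there is a family $\calD$ of $4d+2$ chambers such that, for every equivariant $\zeta:\R^N\to\R^3$ and every function $\lambda$,
\begin{equation}\label{tile}
|\nabla\zeta|^2-\lambda|\zeta|^2=\sum_{D\in\calD}\mathbf{1}_D\left(|\nabla\zeta_D|^2-\lambda\zeta_D^2\right)\quad\textrm{a.e.}
\end{equation}

Define $\tau\in\R$ by $x/|x|=(e^{i\theta}\sech\tau,\tanh\tau)$, and let
\[
\omega(x):=(e^{id\theta}\sech d\tau,\ \tanh d\tau),\qquad u_*(x,y):=(\omega(x),0).
\]
On $\bbS^2$, the map $\omega$ is the conformal map $z\mapsto z^d$ of degree $d$, and the mean value of $|\nabla\omega|^2$ is $2d$.
The map $u_*$ is admissible and is singular on the axis.
If $h:\R^N\to S$ is homogeneous (always of degree zero), then
\begin{equation}\label{hom}
\Theta(h):=\Theta(h;0,r)=\frac{1}{2(N-2)|S|}\int_S|\nabla h|^2 .
\end{equation}
The mean value of $|x|^{-2}$ over $S$ is $N-2$. Hence $\Theta(u_*)=d$.

\begin{proposition}\label{class}
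Let $h=(v,W):\R^N\to S$ be weakly harmonic, homogeneous and independent of $y$. Suppose that $v$ is admissible and that $W$ is invariant under $O(2)\times O(1)$. Then $h$ is constant or $h=u_*$.
\end{proposition}

\begin{proof}
The coordinates $(\tau,\theta)$ are conformal on $\bbS^2$. Write $h=(f_1(\tau)e^{id\theta},g(\tau))$ with $g:=(v^3,W)$. The functions $f_1$ and $W$ are even, and
\[
f_1''=(d^2-\lambda)f_1,\quad g''=-\lambda g,\quad \lambda:=(f_1')^2+|g'|^2+d^2f_1^2\in L^1(\R).
\]
Solutions of this system are smooth. Since $f_1^2+|g|^2=1$, the function $(f_1')^2+|g'|^2-d^2f_1^2$ is constant. It is integrable, so it is zero, and $\lambda=2d^2f_1^2$.
If $f_1\equiv0$, then $h$ is constant.
Otherwise $f_1$ is a nontrivial nonnegative even solution in $H^1(\R)$ of $f_1''=d^2(1-2f_1^2)f_1$, so $f_1=\sech d\tau$.
Then $W(0)=0$ because $f_1(0)=1$, and $W'(0)=0$ because $W$ is even. Hence $W\equiv0$, and admissibility gives $v^3=\tanh d\tau$.
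\end{proof}

\section{Proof of Theorem~\ref{B}}

A reflection of the target changes the sign of the degree, so it suffices to consider $d\ge1$.
We begin with the boundary data. Define $t\in[0,\pi/2]$ by $\tan t=|x|/|y|$.

\begin{lemma}\label{data}
For each $k\ge1$ there are $\delta_k>0$ and a linear map $\R^{k+1}\ni a\mapsto\psi_a\in C_c^\infty(0,\pi/2)$ such that $|\psi_a|\le1$ for $|a|\le1$, and such that the homogeneous maps
\[
g_a:=\left(\cos\psi_a(t)\,\omega(x),\ \sin\psi_a(t)\,\frac{y}{|y|}\right)
\]
satisfy $\Theta(g_a)\le d-\delta_k$ for $|a|=1$.
\end{lemma}

\begin{proof}
Let $g$ be defined in this way from $\psi\in C_c^\infty(0,\pi/2)$. On $S$ we have
\[
|\nabla g|^2=\psi_t^2+\frac{\cos^2\psi}{\sin^2t}|\nabla_{\bbS^2}\omega|^2+(l-1)\frac{\sin^2\psi}{\cos^2t},
\]
and the volume element is $\sin^2t\cos^{l-1}t\,dt$ times that of $\bbS^2\times\bbS^{l-1}$.
Let $s:=\log\tan t$, so that $dt=\sin t\cos t\,ds$. By (\ref{hom}), there is $c>0$ such that
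\begin{equation}\label{diff}
\Theta(g)-d=c\int_\R\left\{\psi_s^2-\left(2d\cos^2t-(l-1)\sin^2t\right)\sin^2\psi\right\}\sin t\cos^{l-2}t\,ds .
\end{equation}
Let $Q(\psi)$ be the integral in (\ref{diff}) with $\sin^2\psi$ replaced by $\psi^2$.
As $s\to-\infty$, the form $Q$ is asymptotic to $Q_0(\psi):=\int(\psi_s^2-2d\psi^2)e^s\,ds$, whose Euler--Lagrange equation is
\begin{equation}\label{spiral}
\psi_{ss}+\psi_s+2d\psi=0 .
\end{equation}
The characteristic roots are $-\frac12\pm i\nu$ with $\nu^2=2d-\frac14>0$, so the origin is a spiral point.
We have $Q_0(e^{-s/2}\zeta)=\int(\zeta_s^2-\nu^2\zeta^2)\,ds$ for $\zeta\in C_c^\infty(\R)$. Hence there is $\xi\in C_c^\infty(\R)$ with $Q_0(\xi)<0$.
Then
\[
Q(\xi(\,\cdot\,+b))=e^{-b}\left(Q_0(\xi)+o(1)\right)<0\ \ \textrm{for large}\ \ b.
\]
Choose $k+1$ such translates $\xi_0,\ldots,\xi_k$ with disjoint supports, and put $\psi_a:=\kappa\sum_ia_i\xi_i$.
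The right-hand side of (\ref{diff}) is $c\kappa^2\sum_ia_i^2Q(\xi_i)+O(\kappa^4)$, uniformly for $|a|=1$. It remains to take $\kappa>0$ small.
\end{proof}

Let $\calS$ be the set of admissible solutions $u$ of (\ref{GL}) such that $|u|\le1$, $\Theta(u)\le d$, and
\begin{equation}\label{stab}
\int(1-|u|^2)\eta^2\le\int|\nabla\eta|^2\ \ \textrm{for every chamber $D$ and every}\ \ \eta\in C_c^\infty(D).
\end{equation}
By (\ref{mon}), each $u\in\calS$ satisfies
\begin{equation}\label{morrey}
\Theta(u;P,r)\le d\ \ \textrm{for all $P$ and $r$.}
\end{equation}
By interior estimates, $\calS$ is compact in $C^2_{\rm loc}(\R^N)$.
We fix a sequence $\Phi_1,\Phi_2,\ldots$ in $C_c^\infty(\R^N;\R^l)$ that is dense in $L^1(\R^N;\R^l)$.

\begin{lemma}\label{exist}
For each $k\ge1$ there is $u_k=(v_k,W_k)\in\calS$ such that
\[
\Theta(u_k)\le d-\delta_k\qquad\textrm{and}\qquad\int W_k\cdot\Phi_i=0\ \ (1\le i\le k).
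\]
\end{lemma}

\begin{proof}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$.
Let $R\ge2$ be so large that $B:=B_R(0)$ contains the supports of $\Phi_1,\ldots,\Phi_k$.
For $|a|\le1$ we use the smooth admissible data
\[
\gamma_a=(\gamma_a^v,\gamma_a^W):=\chi(|x|)\,g_a\ \ \textrm{on}\ \ \partial B .
\]
Note that $\gamma^v_{-a}=\gamma^v_a$ and $\gamma^W_{-a}=-\gamma^W_a$, and that $(\gamma_a^v)_D\not\equiv0$ on $D\cap\partial B$ for each chamber $D$.

First, let $c:\bar B\to[0,1]$ be continuous and $G$-invariant. We show that
\begin{equation}\label{veq}
-\Delta v=(c-|v|^2)v\ \ \textrm{in}\ \ B,\qquad v=\gamma_a^v\ \ \textrm{on}\ \ \partial B
\end{equation}
has exactly one continuous admissible solution with $|v|\le1$.
The continuous admissible maps with $|v|\le1$ form a closed convex set. For $v$ in this set, let $\hat v$ solve
\[
(-\Delta+2)\hat v=(2+c-|v|^2)v\ \ \textrm{in}\ \ B,\qquad \hat v=\gamma^v_a\ \ \textrm{on}\ \ \partial B.
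\]
The factor $2+c-|v|^2$ is positive, and the right-hand side has norm at most $(3-|v|^2)|v|\le2$.
The maximum principle in $B$ gives $|\hat v|\le1$, and the maximum principle in $D\cap B$ gives $\hat v_D\ge0$.
By Schauder's fixed point theorem, (\ref{veq}) has a solution in the set.
Every such solution belongs to $C^1(\bar B)$, and $v_D>0$ in $D\cap B$ by the strong maximum principle.

For uniqueness we argue in the spirit of \cite{BO86}. Let $v$ and $\tilde v$ be two such solutions, and put $\zeta:=v-\tilde v$, $\lambda:=c-|v|^2$ and $\tilde\lambda:=c-|\tilde v|^2$.
Then $(-\Delta-\lambda)\zeta=(\lambda-\tilde\lambda)\tilde v$ and $(-\Delta-\tilde\lambda)\zeta=(\lambda-\tilde\lambda)v$. Hence
\[
\int_B\left(|\nabla\zeta|^2-\lambda|\zeta|^2\right)+\int_B\left(|\nabla\zeta|^2-\tilde\lambda|\zeta|^2\right)=-\int_B\left(|v|^2-|\tilde v|^2\right)^2\le0 .
\]
By (\ref{tile}) and Proposition~\ref{facts}~(ii), $\zeta_D$ is a constant multiple of $v_D$ in $D\cap B$ for each $D\in\calD$.
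On $D\cap\partial B$ we have $\zeta_D=0$ and $v_D\not\equiv0$. Thus $\zeta=0$.

Second, we solve for $W$ and $a$. Let $\calX$ be the Banach space of continuous equivariant maps $W:\bar B\to\R^l$ with the supremum norm.
For $W\in\calX$ and $|a|\le1$, put $\bar W:=W/\max\{1,|W|\}$, and let $v[W,a]$ be the solution of (\ref{veq}) with $c=1-|\bar W|^2$.
By elliptic estimates and uniqueness, $v[W,a]$ depends continuously on $(W,a)$, and $v[-W,-a]=v[W,a]$.
Define $T=T(W,a)\in\calX$ by
\[
(-\Delta+2)T=\left(3-|\bar W|^2-|v[W,a]|^2\right)\bar W\ \ \textrm{in}\ \ B,\qquad T=\gamma^W_a\ \ \textrm{on}\ \ \partial B .
\]
The map $T$ is continuous, compact and odd in $(W,a)$. As above, $|T|\le1$.
Let $\Omega:=\{\|W\|<2\}\times\{|a|<1\}\subset\calX\times\R^{k+1}$. The map
\[
(W,a)\mapsto\left(W-T(W,a),\ \int W\cdot\Phi_1,\ \ldots,\ \int W\cdot\Phi_k,\ 0\right)
\]
is an odd compact perturbation of the identity on $\bar\Omega$, and its values lie in a hyperplane.
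By Proposition~\ref{facts}~(iii) it has a zero $(W,a)\in\partial\Omega$.
Since $\|W\|=\|T(W,a)\|\le1$, we have $\bar W=W$ and $|a|=1$.

Thus $u^R:=(v[W,a],W)$ is an admissible solution of the Ginzburg--Landau system in $B$. It equals $\gamma_a$ on $\partial B$ and satisfies the $k$ constraints.
It is smooth up to the boundary. Since $\Delta|u^R|^2\ge2(|u^R|^2-1)|u^R|^2$, we have $|u^R|\le1$.
Proposition~\ref{facts}~(ii) with $\phi=v[W,a]_D$ gives (\ref{stab}) for $\eta\in C_c^\infty(D\cap B)$.

Third, we estimate the energy. We have $\gamma_a=g_a$ outside $\{|x|<1\}\cap\partial B$. This set has area $O(R^{N-4})$, and the tangential gradient $\nabla_T\gamma_a$ is bounded on it, uniformly in $R$ and $a$.
By (\ref{poh}), (\ref{hom}) and Lemma~\ref{data},
\begin{align*}
\Theta(u^R;0,R)&\le\frac{R^{3-N}}{(N-2)|S|}\int_{\partial B}\left(\frac12|\nabla_T\gamma_a|^2+\frac14(1-|\gamma_a|^2)^2\right)\\
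&\le\Theta(g_a)+\frac{C}{R}\le d-\delta_k+\frac CR .
\end{align*}
By (\ref{mon}), the same bound holds for $\Theta(u^R;0,r)$ with $r\le R$.
Along a sequence $R\to\infty$ the maps $u^R$ converge in $C^2_{\rm loc}(\R^N)$, and the limit has all the required properties.
\end{proof}

We have not yet shown that $|u_k|\to1$. For this purpose we study rescalings of elements of $\calS$.

\begin{lemma}\label{compact}
Let $u_j\in\calS$, let $r_j\to\infty$, and let $Y_j$ be points of the axis. Put
\[
\hu_j(X):=u_j(Y_j+r_jX),\qquad e_j(X):=r_j^2\,e(u_j)(Y_j+r_jX).
\]
Along a subsequence the following hold.

{\rm (i)} $\hu_j$ converges strongly in $H^1_{\rm loc}(\R^N)$ to a weakly harmonic map $h:\R^N\to S$, and $e_j\to\frac12|\nabla h|^2$ in $L^1_{\rm loc}(\R^N)$.

{\rm (ii)} For all $P$ and $0<b_1<b_2$ we have $\Theta(h;P,b_2)\le d$ and
\[
\Theta(h;P,b_2)-\Theta(h;P,b_1)=\frac1{|S|}\int_{B_{b_2}(P)\setminus B_{b_1}(P)}\frac{|(X-P)\cdot\nabla h|^2}{|X-P|^N}.
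\]

{\rm (iii)} If $\Theta(h;P,r)\to0$ as $r\to0$, then the functions $e_j$ are uniformly bounded in a neighborhood of $P$. In particular, $h$ is Lipschitz there.
\end{lemma}

\begin{proof}
Let $\lambda_j:=r_j^2(1-|\hu_j|^2)\ge0$. Then
\[
-\Delta\hu_j=\lambda_j\hu_j,\qquad e_j=\frac12|\nabla\hu_j|^2+\frac14\lambda_j(1-|\hu_j|^2).
\]
By (\ref{morrey}), $\int_{B_r(P)}e_j\le Cr^{N-2}$ for all $P$ and $r$.
Hence a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a map $h$ with $|h|=1$.
The identities ${\rm div}(\hu_j^\alpha\nabla\hu_j^\beta-\hu_j^\beta\nabla\hu_j^\alpha)=0$ pass to the limit. For maps into $S$ they are equivalent to weak harmonicity, as in \cite{C89}.

Let $D$ be a chamber, and let $\zeta\in C_c^\infty(D)$. We test the equation for $\hu_j$ with $\zeta^2(\hu_j-h)$ and use
\[
2\hu_j\cdot(\hu_j-h)=|\hu_j-h|^2-(1-|\hu_j|^2).
\]
This gives
\[
\int\zeta^2|\nabla(\hu_j-h)|^2+\frac12\int\zeta^2\lambda_j(1-|\hu_j|^2)=\frac12\int\lambda_j\zeta^2|\hu_j-h|^2+o(1).
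\]
The map $X\mapsto Y_j+r_jX$ preserves $D$. Therefore (\ref{stab}), applied to the components of $\zeta(\hu_j-h)$, bounds the right-hand side by
\[
\frac12\int|\nabla(\zeta(\hu_j-h))|^2+o(1)=\frac12\int\zeta^2|\nabla(\hu_j-h)|^2+o(1).
\]
Hence $\nabla\hu_j\to\nabla h$ in $L^2$ and $\lambda_j(1-|\hu_j|^2)\to0$ in $L^1$ on compact subsets of $\{x\neq0\}$.
For fixed $b$ and small $\sigma$, the set $\{|x|<\sigma\}\cap B_b(0)$ is covered by $C\sigma^{-l}$ balls of radius $2\sigma$. The integral of $e_j$ over it is thus at most $C\sigma^{N-2-l}=C\sigma$, uniformly in $j$. This proves (i).

Assertion (ii) follows by passing to the limit in (\ref{morrey}) and in the integrated form of (\ref{mon}).
For (iii), choose $\sigma$ with $\Theta(h;P,2\sigma)<2^{2-N}\e_0$. By (i), for large $j$ and all $X\in B_\sigma(P)$ we have $\Theta(u_j;Y_j+r_jX,r_j\sigma)\le\e_0$. Proposition~\ref{eps} gives $e_j\le16\sigma^{-2}$ in $B_\sigma(P)$.
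\end{proof}

We call $h$ a \emph{limit cone} if it arises in Lemma~\ref{compact} with $Y_j=0$ and is homogeneous. A limit cone is admissible.
If the sequence $u_j=u$ is constant and $Y_j=0$, then $\Theta(h;0,r)=\Theta(u)$ for all $r$, so $h$ is a limit cone by (ii). We then call $h$ a \emph{blow-down} of $u$.

\begin{lemma}\label{cone}
Let $h=(v,W)\neq u_*$ be a limit cone such that $f_1\not\equiv0$ and $f_2\not\equiv0$ in (\ref{ansatz}). Then $h$ is smooth in $\R^N\setminus\{0\}$, and $\Theta(h)<d$.
\end{lemma}

\begin{proof}
In each chamber $D$, the function $v_D$ is nonnegative and nontrivial, and $-\Delta v_D=|\nabla h|^2v_D\ge0$. Hence $v_D$ has a positive lower bound on each compact subset of $D$.
By Proposition~\ref{facts}~(i), $h$ is smooth in $\{x\neq0\}$.

Let $P\in S$ be a point of the axis. By Lemma~\ref{compact}~(ii), $\Theta(h;P,r)$ is nondecreasing in $r$. It tends to $\Theta(h)\le d$ as $r\to\infty$, and to some $\Theta_0\ge0$ as $r\to0$. We show that $\Theta_0=0$.

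Take $\sigma_i\to0$ and put $h_i(X):=h(P+\sigma_iX)$. Let $\hu_j$ be the sequence that converges to $h$. Choose $j=j(i)$ such that $r_j\sigma_i\ge i$ and
\[
\|\hu_j(P+\sigma_i\,\cdot\,)-h_i\|_{H^1(B_i(0))}\le1/i .
\]
Lemma~\ref{compact} applies to the maps $\hu_j(P+\sigma_iX)=u_j(r_jP+r_j\sigma_iX)$.
Thus a subsequence of $h_i$ converges strongly in $H^1_{\rm loc}$ to a weakly harmonic map $h_0$ that satisfies (ii). Since $\Theta(h_0;0,r)=\Theta_0$ for all $r$, the map $h_0$ is homogeneous.

The homogeneity of $h$ gives $y\cdot\nabla_yh=-x\cdot\nabla_xh$. By (\ref{ansatz}), the derivatives of $h$ along the spheres $\{|y|={\rm const}\}$ are bounded by $C/|y|$.
Hence, on each compact set, $|\nabla_yh_i|\le C\sigma_i(|\nabla h_i|+1)$ for large $i$, and $h_0$ is independent of $y$.
Moreover, $h_0$ inherits from $h$ the equivariance under $O(2)\times O(1)$ and the inequalities $v_D\ge0$.
Proposition~\ref{class} shows that $\Theta_0\in\{0,d\}$.

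Suppose that $\Theta_0=d$. Then $\Theta(h;P,r)$ is constant, so $(X-P)\cdot\nabla h=0$. Since $X\cdot\nabla h=0$, we get $P\cdot\nabla h=0$.
By equivariance this holds for every point $P\in S$ of the axis. Thus $h$ is independent of $y$, and Proposition~\ref{class} gives $h=u_*$, contrary to the assumption.
Hence $\Theta_0=0$. By Lemma~\ref{compact}~(iii), $h$ is continuous near $P$, and by Proposition~\ref{facts}~(i) it is smooth there.

Finally, let $\lambda:=|\nabla h|^2$, which is bounded on $S$. For each chamber $D$, the function $v_D$ is a positive solution of $-\Delta_Sv_D=\lambda v_D$ in $D\cap S$, and $\omega_D\in H^1_0(D\cap S)$.
Since $|\omega|=1$, (\ref{tile}) and Proposition~\ref{facts}~(ii) give
\[
\int_S|\nabla\omega|^2-\int_S|\nabla h|^2=\sum_{D\in\calD}\int_{D\cap S}\left(|\nabla\omega_D|^2-\lambda\omega_D^2\right)\ge0 .
\]
In the case of equality, $\omega^3$ would be a constant multiple of $v^3$ in $\{x_3>0\}\cap S$. This is impossible, because $v^3$ is continuous on $S$ and $\omega^3=\tanh d\tau$ has no limit at points of the axis. By (\ref{hom}), $\Theta(h)<\Theta(u_*)=d$.
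\end{proof}

It remains to check that Lemma~\ref{cone} applies to the blow-downs of $u_k$. This is where the $k$ constraints are used.
Fix $\eta_0>0$ smaller than the $L^2(B_1(0))$-norms of both $(\omega^1,\omega^2)$ and $\omega^3$.
Then every admissible map $h$ with $\|h-u_*\|_{L^2(B_1(0))}\le\eta_0$ has $f_1\not\equiv0$ and $f_2\not\equiv0$.
For $u\in\calS$ we consider the continuous function
\[
m(u,r):=\|u(r\,\cdot\,)-u_*\|_{L^2(B_1(0))},\qquad r>0.
\]

\begin{lemma}\label{near}
The sequence in Lemma~\ref{exist} has a subsequence $u_j$ such that $\Theta(u_j)\to d$ and such that, for each $j$, $m(u_j,r)<\eta_0$ for all large $r$.
\end{lemma}

\begin{proof}
Along a subsequence, $u_k$ converges in $C^2_{\rm loc}$ to some $u_\infty=(v_\infty,W_\infty)\in\calS$.
We have $\int W_\infty\cdot\Phi_i=0$ for all $i$, so $W_\infty\equiv0$.

Let $h$ be a blow-down of $u_\infty$. Then $h=(v,0)$ with $|v|=1$.
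Neither $\sgn x_3$ nor $e^{id\theta}$ belongs to $H^1_{\rm loc}(\R^N)$, so $f_1\not\equiv0$ and $f_2\not\equiv0$.
Also $h$ is not continuous in $\R^N\setminus\{0\}$, since otherwise $v$ would vanish on the axis.
By Lemma~\ref{cone}, $h=u_*$. Therefore
\[
\Theta(u_\infty)=d\qquad\textrm{and}\qquad m(u_\infty,r)\to0\ \ \textrm{as}\ \ r\to\infty .
\]
We can thus choose radii $R_j\ge j$ and a further subsequence $u_j$ such that
\begin{equation}\label{pinch}
\Theta(u_j;0,R_j)>d-\frac1j\qquad\textrm{and}\qquad m(u_j,jR_j)<\frac1j .
\end{equation}
In particular $\Theta(u_j)\to d$.

We claim that, for large $j$, $m(u_j,r)<\eta_0$ for all $r\ge jR_j$.
If not, then along a subsequence there are $r_j\ge jR_j$ with $m(u_j,r_j)=\eta_0$. Let $h$ be a limit of $u_j(r_j\,\cdot\,)$ given by Lemma~\ref{compact}.
By (\ref{pinch}) and (\ref{mon}), $\Theta(h;0,b)=d$ for every $b>0$. Hence $h$ is a limit cone with $\Theta(h)=d$ and $\|h-u_*\|_{L^2(B_1(0))}=\eta_0$.
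This contradicts Lemma~\ref{cone}. We discard finitely many $j$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $u_j$ be given by Lemma~\ref{near}. Since $\Theta(u_j)<d$ and $\Theta(u_j)\to d$, we may assume that $\Theta(u_j)$ is strictly increasing.
Fix $j$ and write $u=(v,W)$ for $u_j$.

Every blow-down $h$ of $u$ satisfies $\|h-u_*\|_{L^2(B_1(0))}\le\eta_0$, and $h\neq u_*$ because $\Theta(h)=\Theta(u)<d$. By Lemma~\ref{cone}, $h$ is smooth in $\R^N\setminus\{0\}$.
We deduce that
\begin{equation}\label{decay}
e(u)(X)\le C|X|^{-2}.
\end{equation}
Otherwise there are $X_i$ with $|X_i|^2e(u)(X_i)\to\infty$. Then $r_i:=|X_i|\to\infty$. We may assume that $X_i/r_i\to P\in S$ and that $u(r_i\,\cdot\,)$ converges to a blow-down.
The blow-down is smooth near $P$, and we obtain a contradiction with Lemma~\ref{compact}~(iii).

By (\ref{decay}), $|\nabla u|=O(|X|^{-1})$, and $q:=1-|u|^2\ge0$ tends to zero at infinity. Since $-\Delta q+2|u|^2q=2|\nabla u|^2$, we have
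\[
-\Delta q+q\le C|X|^{-2}\ \ \textrm{for large}\ \ |X| .
\]
The function $|X|^{-2}$ is superharmonic for $N\ge4$. Comparison with a large multiple of it gives $q=O(|X|^{-2})$, which proves (\ref{rate}).

Finally we compute the degree. Since $m(u,r)<\eta_0$ for large $r$, each $v_D$ is nontrivial, and hence positive in $D$. It follows that $v\cdot\omega>0$ in $\{x\neq0\}$.
Take $R$ so large that $|u|\ge1/2$ in $\{|X|\ge R\}$.
On $\{x=0\}\cap\partial B_R(0)$ we have $v=0$ and $W=w\,y/|y|$, where $w$ is a nonzero constant.
The map $(v,-W)$ is also a solution, so we may assume that $w>0$. Let
\[
J(x,y):=(|x|\,\omega(x),\,y).
\]
At no point of $\partial B_R(0)$ is $u$ a negative multiple of $J$. Indeed, this is excluded by $v\cdot\omega>0$ if $x\neq0$, and by $w>0$ if $x=0$.
Thus the linear homotopy between $u$ and $J$ does not vanish on $\partial B_R(0)$.
On the sphere, $J$ is the $l$-fold suspension of $\omega:\bbS^2\to\bbS^2$. Hence $\deg_\infty u=d$.
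\end{proof}

\section{Infinitely many solutions of degree zero}

A small change of the symmetry class gives the remaining degree.

\begin{proposition}
Let $N\ge4$. There are solutions $u_1,u_2,\ldots$ of (\ref{GL}) that satisfy (\ref{rate}), $\deg_\infty u_j=0$ and $\Theta(u_1)<\Theta(u_2)<\cdots\to1$.
\end{proposition}

\begin{proof}
We take $d=1$ and let $W$ be a real-valued $G$-invariant function. In other words, we replace $y/|y|$ by $1$ in (\ref{ansatz}) and in $g_a$, and we look for solutions with values in $\R^4\subset\R^N$. The functions $\Phi_i$ are now scalar.

In Lemma~\ref{data}, the terms with the factor $l-1$ disappear from $|\nabla g|^2$ and from (\ref{diff}). The limit form $Q_0$ is unchanged, so the lemma holds.
The proofs of Lemmas~\ref{exist}--\ref{near} use only the following properties of the class of maps $W$: it is a linear space, closed under limits; it is preserved by the Laplacian and by multiplication by invariant functions; $W$ and $|W|$ are invariant under $O(2)\times O(1)$ and $G$, respectively; and the derivatives of a bounded $W$ along the spheres $\{|y|={\rm const}\}$ are bounded by $C/|y|$.
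All of these hold in the new class, so the lemmas remain valid, and so does the proof of (\ref{rate}).

In the computation of the degree we may again assume that $W>0$ on $\{x=0\}\cap\partial B_R(0)$. We replace $J$ by $(x,|y|,0,\ldots,0)$.
This map does not send the sphere onto itself, so $\deg_\infty u_j=0$.
\end{proof}

\end{document}
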